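\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{booktabs}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\Pack}{\textsc{Packing}}
\newcommand{\Sched}{\textsc{Scheduling}}
\newcommand{\Tile}{\textsc{Tiling}}
\newcommand{\Ord}{\textsc{Ordering}}
\newcommand{\vin}{\operatorname{in}}
\newcommand{\vout}{\operatorname{out}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\e}{\mathbf{e}}

\title{Two dimensional strip packing with a constant number\\ of item types is NEXP-complete}
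\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two-dimensional strip packing when the rectangles come in a constant number of types, each given by its width, its height and its number of copies in binary. In one dimension this restriction makes bin packing solvable in polynomial time. We show that in two dimensions, for some constant number of types, deciding whether a given height suffices is $\NEXP$-complete. Hence the problem is not in $\NP$, without any complexity assumption, and it has no pseudo-polynomial algorithm unless $\EXP=\NEXP$. The same holds for parallel task scheduling and for tiling a rectangle with a constant number of brick types in unlimited supply. Furthermore, we determine the effect of bounding the strip width $W$. The problem is polynomial for $W\le 3$, and $\PSPACE$-complete from $W=4$ up to widths polynomial in the input length. As a consequence, the lower bound of $5/4$ on the approximation ratio already holds for a constant number of types, unless $\cP=\PSPACE$.
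\end{abstract}

\section{Introduction}

In this paper, strip packing is specified by a strip width $W$ and $d$ \emph{item types}. Type $i$ has a width $w_i$, a height $h_i$ and a multiplicity $n_i$, so there are $n=\sum_i n_i$ items. All numbers are positive integers written in binary. A \emph{packing} places each item, without rotating it, at an integral position in the strip such that the items have disjoint interiors. We write $\OPT$ for the smallest height of a packing.

A \emph{schedule} in $W\times H$ only assigns to each item an integral interval $[y,y+h_i)\subseteq[0,H)$, such that the items present at any height have total width at most $W$. It is \emph{perfect} if this total equals $W$ at every height in $[0,H)$. Every packing induces a schedule. Given $W$ and $H$, we consider three questions.
\begin{itemize}
\item \Pack: Is $\OPT\le H$?
\item \Sched: Do the items have a schedule in $W\times H$? This is parallel task scheduling on $W$ machines with deadline $H$.
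\item \Tile: Can $W\times H$ be filled exactly by non-overlapping copies of the types, if every type is available in unlimited supply? In this case we call the types \emph{bricks}.
\end{itemize}

Instances with few types are common in manufacturing, where an order lists a few formats in large quantities. They are also the target of the rounding steps in approximation algorithms. In one dimension, few types make the problem easy. Bin packing has a dynamic program with running time $n^{\mathcal O(d)}$. With binary multiplicities it lies in $\NP$ \cite{ES06}, and for fixed $d$ it lies in $\cP$ \cite{GR20}.

In two dimensions the known algorithms do more than round. The pseudo-polynomial $(4/3+\eps)$-approximation of Jansen and Rau \cite{JR17}, for example, also rearranges an optimal packing into a constant number of boxes, and pays for this with a constant fraction of the height. Some loss is unavoidable in general \cite{AKPP17,HJRS20}, but the instances that show this have an unbounded number of types. This leaves a basic question. If the number of types is constant, can we find the optimal height efficiently, or at least certify it by a short description of a packing?

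\paragraph{Results and methodology.}
Both parts of the question have a negative answer.

\begin{thm}\label{thm:nexp}
There is a constant $d$ such that \Pack, \Sched\ and \Tile\ are $\NEXP$-complete on instances with at most $d$ types. For \Pack\ and \Tile\ this remains true if rotations by $90$ degrees are allowed.
\end{thm}

\begin{cor}\label{cor:nexp}
With at most $d$ types, none of the three problems is in $\NP$, and so none has a polynomial-time algorithm. Unless $\EXP=\NEXP$, none can be solved in time polynomial in the numerical values of the input, such as $n$, $W$ and $H$.
\end{cor}

The first statement is unconditional. It rules out every format that describes optimal packings in polynomial length and can be checked in polynomial time. The second statement shows that the $n^{\mathcal O(d)}$ algorithm for bin packing has no analogue in two dimensions, unless $\EXP=\NEXP$.

The main difficulty is that identical rectangles can always be grouped into large blocks, so a few types seem unable to enforce any intricate pattern. We overcome it in two steps. First, we force one chain of interlocking bricks to run from the bottom of the rectangle to the top and to follow the transitions of a finite automaton. The key to this is Lemma~\ref{lma:walk}. Second, we fill the remaining width with copies of a single brick of height $P$. In a column of such bricks, all horizontal edges lie at the same height modulo $P$. Only the chain can change this residue, and so the residues can serve as the tape of a Turing machine.

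This construction needs a strip that is exponentially wide in the input length. Our second result describes narrower strips.

\begin{thm}\label{thm:pspace}
There is a constant $d$ such that, for each fixed $W\ge4$, \Pack\ with at most $d$ types is $\PSPACE$-complete. \Pack\ is in $\PSPACE$ whenever $W$ is polynomially bounded in the input length. For $W\le3$ and any fixed number of types it is in $\cP$.
\end{thm}

\begin{cor}\label{cor:apx}
Unless $\cP=\PSPACE$, no polynomial-time algorithm approximates the value $\OPT$ within a factor smaller than $5/4$ on instances with at most $d$ types.
\end{cor}

\paragraph{Related work.}
For explicitly listed items, Kenyon and R\'emila \cite{KR00} gave an asymptotic approximation scheme, and Harren, Jansen, Pr\"adel and van Stee \cite{HJPS14} gave a polynomial algorithm with absolute ratio $5/3+\eps$. In pseudo-polynomial time, Nadiradze and Wiese \cite{NW16} reached $1.4+\eps$. This was improved to $4/3+\eps$ by Jansen and Rau \cite{JR17} and by G\'alvez, Grandoni, Ingala and Khan \cite{GGIK16}, and then to $5/4+\eps$ by Jansen and Rau \cite{JR19}. Adamaszek et al.\ \cite{AKPP17} proved a lower bound of $12/11$ for pseudo-polynomial algorithms. Henning, Jansen, Rau and Schmarje \cite{HJRS20} raised it to $5/4$.

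The four-column pattern in Section~\ref{sec:four}, and the method of analysing it by comparing digits, come from \cite{HJRS20}. There the number of types grows with the input, and the pattern creates gaps of prescribed size. We force it with a constant number of types and let the gaps vary, so that they hold the state of a computation.

For few types, Bloch-Hansen, Solis-Oba and Yu \cite{BSY22} gave algorithms whose error is an additive multiple of the largest item height. The pallet loading problem asks how many copies of one rotatable rectangle fit into a given rectangle. Its complexity is a long-standing open problem, and it is not known to be in $\NP$ \cite{TOPP}. \Tile\ with two bricks has a simple characterization \cite{BM04}. If the brick sizes are fixed, the tileability of all sufficiently large rectangles is governed by algebraic conditions \cite{Barnes82}. We are not aware of an earlier hardness result for packing a constant number of rectangle types into a rectangle.

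Closest to Theorem~\ref{thm:nexp} is the work of Pak and Yang \cite{PY13}. They found a fixed set of rectangles for which tiling a simply connected region is $\NP$-complete. In their reduction the boundary of the region carries the input and enforces the pattern, which is not possible when the region is a rectangle. Gottesman and Irani \cite{GI13} showed that tiling an $N\times N$ square under fixed matching rules is $\NEXP$-complete, and we encode the input in a single number as they do. Storing data in time offsets is a familiar idea from timed automata \cite{AD94}.

\paragraph{Organization of this paper.}
Section~\ref{sec:mult} shows that it suffices to work with bricks in unlimited supply. In Section~\ref{sec:walker} we define a simple machine, called a walker, and translate it into bricks. In Section~\ref{sec:tm} a walker simulates a Turing machine, which gives Theorem~\ref{thm:nexp}. Section~\ref{sec:four} proves Theorem~\ref{thm:pspace} and can be read independently.

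\section{Removing the multiplicities}\label{sec:mult}

A reduction cannot know how often each brick is used in a tiling. We therefore supply more copies than necessary and reserve room for the surplus. A frame keeps this room apart from the rectangle that we want to tile.

\begin{lma}\label{lma:frame}
From $d$ bricks and a rectangle $W\times H$ we can compute in polynomial time $d+4$ item types with multiplicities and a rectangle $W'\times H'$ with the following properties.
\begin{enumerate}
\item[(i)] If the bricks tile $W\times H$, the items can be packed into $W'\times H'$.
\item[(ii)] If the items have a schedule in $W'\times H'$, some multiset of bricks has a perfect schedule in $W\times H$.
\end{enumerate}
For fixed $d$, the new numbers are bounded by a polynomial in the old ones.
\end{lma}

\begin{proof}
Define $\Lambda=2W\prod_i w_i$, $A=\Lambda+1$ and
\[
H_1=(\Lambda-1)H,\qquad H_2=(WH+1)\sum_i w_ih_i-WH,\qquad W'=2A+W,\qquad H'=H+2+H_1+H_2 .
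\]
We take $\Lambda(WH+1)$ copies of each brick. We add two \emph{bars} of size $(A+W)\times1$, two \emph{posts} of size $A\times(H+1)$, and two \emph{blocks} of sizes $(W'-W)\times H_1$ and $(W'-\Lambda)\times H_2$. The bars and posts have total area $W'(H+2)-WH$, and the bricks have total area $WH+WH_1+\Lambda H_2$. Together with the blocks this gives exactly $W'H'$.

(i) Consider a tiling that uses $u_i\le WH$ copies of brick $i$. We arrange the bars and posts as a pinwheel of size $W'\times(H+2)$ around a hole of size $W\times H$, and put the tiling into the hole. The blocks are stacked above the pinwheel. Next to the first block we stack $\Lambda-1$ further copies of the tiling. Now $\Lambda(WH+1-u_i)$ copies of brick $i$ remain. They form $(WH+1-u_i)w_i$ complete rows of width $\Lambda$. Since $\sum_i u_iw_ih_i=WH$, all these rows together have height $H_2$, and they fit next to the second block.

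(ii) By the area count the schedule is perfect. Each of the six added items has width at least $A$, and each block has width larger than $W'-A$. So a block shares no height with another added item. The heights not covered by a block have total length $H+2$, and the bars and posts have total height $2(H+2)$. No three of them share a height, because $3A>W'$. Hence exactly two of them are present at each height not covered by a block.

The two bars cannot share a height. So a bar and a post are present for a total length of $2$, and both posts are present on an interval $J$ of length $H$. In the unit intervals directly below and above $J$ only one post is present. There it is accompanied by a bar, and these two items use the whole width $W'$. Therefore each brick that meets $J$ lies inside $J$. At every height of $J$ these bricks have total width $W'-2A=W$.
\end{proof}

\section{Turning a walker into bricks}\label{sec:walker}

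A \emph{walker} moves along the integer line and carries $k\ge1$ indistinguishable pebbles. It has a finite set of states, among them two distinct states $q_0$ and $q_f$, and a finite set of labels. Each state $q$ has a \emph{load} $c(q)\in\{0,\dots,k\}$, and $c(q_0)=c(q_f)=k$. Pebbles that are not carried lie on \emph{sites}. A site is a pair $(p,\sigma)$ of a \emph{cell} $p\in\mathbb Z$ and a label $\sigma$.

The walker has finitely many \emph{instructions}. Each consists of two states $q\ne q_f$ and $q'\ne q_0$, a label $\sigma$, a move $m\in\mathbb Z$ and a \emph{side}, which is left or right. When the walker executes it in state $q$ at cell $p$, the number of pebbles on $(p,\sigma)$ changes by $c(q)-c(q')$. This is allowed only if the number stays non-negative. The walker then goes to cell $p+m$ and enters state $q'$. A \emph{run} starts in $q_0$ at cell $0$ with all sites empty. It is \emph{accepting} if it ends in $q_f$ at cell $0$. Note that the walker can confirm the presence of a pebble by picking it up, but cannot test that a site is empty.

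The sides matter only for the geometry. We follow a run with a left and a right stack, and push each dropped pebble onto the stack named by the instruction. The run is \emph{orderly} if, whenever an instruction picks up $j$ pebbles, the top $j$ pebbles of its stack lie on the site in question. These pebbles are then popped.

\begin{lma}\label{lma:walker}
From a walker and an integer $T\ge1$ we can compute in polynomial time a set of bricks and a rectangle $W\times H$ with the following properties.
\begin{enumerate}
\item[(i)] If the walker has an orderly accepting run of $T$ instructions, the bricks tile $W\times H$.
\item[(ii)] If some multiset of bricks has a perfect schedule in $W\times H$, the walker has an accepting run of $T$ instructions.
\end{enumerate}
If the numbers of states, labels and instructions are fixed, then the number of bricks is bounded by a constant, and all sizes are bounded by a polynomial in $k$, $T$ and the largest absolute value of a move.
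\end{lma}

We first describe the bricks, from which the last statement will be clear. After that we prove (ii) in Lemmas~\ref{lma:decode} to~\ref{lma:legal} and (i) in Lemma~\ref{lma:draw}.

\paragraph{The graph.}
We identify the labels with the integers $3,\dots,\Delta-2$ for a suitable $\Delta\ge5$. Let $R=6T+1$ and $\Theta=2R+6T$. We build a directed graph in which each edge has a load and a vector in $\mathbb Z^2$. The two entries of the vector are called \emph{duration} and \emph{displacement}.

The graph contains the states and two further vertices $s$ and $t$. There is a \emph{start edge} $(s,q_0)$ with vector $(R,-1)$ and a \emph{final edge} $(q_f,t)$ with vector $(R,1)$. Both have load $k$. For each instruction we add a path from $q$ to $q'$ through five new vertices. Its six edges have the vectors
\begin{equation}\label{eq:path}
(1,1),\quad(1,\sigma-1),\quad(1,0),\quad(1,-\sigma),\quad(1,m\Delta+1),\quad(1,-1).
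\end{equation}
If the side is right, the first two edges have load $c(q)$. If it is left, the first three have load $c(q)$. The remaining edges have load $c(q')$. So the path has total displacement $m\Delta$, and the load changes at a vertex that is reached after a displacement of $\sigma$.

We call the vertices other than $s,t$ \emph{inner}, and the edges between inner vertices \emph{ordinary}. No two edges join the same pair of vertices, in either direction. All edges that enter an inner vertex $v$ have the same vector $\vin(v)$, and all edges that leave it have the same vector $\vout(v)$. For a state without entering or leaving edges we use $(1,-1)$ or $(1,1)$, respectively.

The vectors $\vin(v)$ and $\vout(v)$ are linearly independent. At a state their displacements have opposite signs. At any other inner vertex they are consecutive vectors of \eqref{eq:path}, and these differ because $3\le\sigma\le\Delta-2$.

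\paragraph{The bricks.}
We introduce \emph{resources}: a head resource of capacity $1$, a resource of capacity $1$ for each inner vertex, and a pebble resource of capacity $k$. Each brick uses some units of the resources and has a vector.
\begin{itemize}
\item The \emph{edge brick} of an edge $e$ uses the head resource, the resource of each inner vertex that is \emph{not} an endpoint of $e$, and as many pebble units as the load of $e$. It has the vector of $e$.
\item The \emph{link} of an inner vertex $v$ uses the resource of $v$. It has the vector $\vin(v)+\vout(v)$.
\item The \emph{pebble brick} uses one pebble unit. It has the vector $(1,0)$.
\end{itemize}
Number the resources $0,\dots,\kappa-1$, let $C_r$ be the capacity of resource $r$, and let $D=1+\sum_r C_r$. One unit of resource $r$ gets the width $\omega_r=D^\kappa+D^r$. The width of a brick is the total width of its units, and $W=\sum_r C_r\omega_r$.

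Let $M\ge 1$ be the largest absolute displacement of an edge, and let $P=4M\Theta$. A brick with vector $(\tau,\mu)$ gets the height $\tau P+\mu$, and $H=\Theta P$. Every brick satisfies $|\mu|\le M\tau$, so its height is positive.

\begin{lma}\label{lma:decode}
\begin{enumerate}
\item[(a)] A multiset of bricks with total width $W$ uses exactly $C_r$ units of each resource $r$.
\item[(b)] If a multiset of bricks has total height at most $H$ and vector sum $(\tau,\mu)$, then $\tau\le\Theta$ and $|\mu|\le P/4$. In particular, the total height determines the vector sum.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Let $x_r$ be the number of units of resource $r$. We have $\sum_r C_rD^r<D^\kappa$, and hence $W<D^{\kappa+1}$. Each unit is wider than $D^\kappa$, so $\sum_r x_r<D$. Thus both $(x_r)_r$ and $(C_r)_r$ are the lowest $\kappa$ digits of $W$ in base $D$.

(b) We have $\tau(P-M)\le\Theta P<(\Theta+1)(P-M)$. This gives $\tau\le\Theta$ and $|\mu|\le M\Theta=P/4$.
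\end{proof}

Consider a perfect schedule in $W\times H$. By Lemma~\ref{lma:decode}(a), each resource is used exactly to its capacity at each height. In particular, the intervals of the edge bricks partition $[0,H)$. Let $e_1,\dots,e_\ell$ be the corresponding edges from bottom to top. By Lemma~\ref{lma:decode}(b), their vectors sum to $(\Theta,0)$.

\begin{lma}\label{lma:walk}
Possibly after turning the schedule upside down, $e_1,\dots,e_\ell$ is a directed walk from $s$ to $t$ with exactly $6T$ ordinary edges.
\end{lma}

\begin{proof}
For an inner vertex $v$, call a maximal block of consecutive edges incident with $v$ a \emph{$v$-block}. The links of $v$ cover exactly the heights of the $v$-blocks, and they do not overlap. Suppose a $v$-block has $i$ edges entering $v$ and $o$ edges leaving $v$, and is covered by $g$ links. By Lemma~\ref{lma:decode}(b),
\[
i\cdot\vin(v)+o\cdot\vout(v)=g\cdot(\vin(v)+\vout(v)).
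\]
Linear independence gives $i=o$. We say that the block is \emph{balanced}.

If $v$ is an inner endpoint of $e_j$, consider the $v$-block containing $e_j$, up to and including $e_j$. Let $\ex_j(v)$ be its number of entering edges minus its number of leaving edges. Balance has two consequences.
\begin{enumerate}
\item[(1)] If $\ex_j(v)\ne0$, then $j<\ell$ and $e_{j+1}$ is incident with $v$.
\item[(2)] There is no ordinary edge $e_j=(u,v)$ with $\ex_j(u)<0<\ex_j(v)$.
\end{enumerate}
To see (2), note that by (1) the edge $e_{j+1}$ would be incident with both $u$ and $v$. It would therefore be $(u,v)$ again and satisfy the same inequalities, and the sequence could never end.

By (2), the edge $e_1$ is not ordinary. The same argument, read from the top, shows that $e_\ell$ is not ordinary. Since $R<\Theta<3R$, we have $\ell\ge2$, and all other edges are ordinary. Their number is $\Theta-2R=6T$.

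Suppose that $e_1$ is the start edge. We show by induction for $j\le\ell-1$ that $e_1,\dots,e_j$ is a directed walk, and that its last edge $(u,v)$ satisfies $\ex_j(v)=1$ and, if $u$ is inner, $\ex_j(u)=0$. This holds for $j=1$. Assume it holds for some $j<\ell-1$. By (1), the ordinary edge $e_{j+1}$ is incident with $v$. If $e_{j+1}=(u',v)$, then $\ex_{j+1}(v)=2$ and $\ex_{j+1}(u')=-1$, whether or not $u'=u$. This contradicts (2). So $e_{j+1}=(v,v')$ with $v'\ne u$, and we get $\ex_{j+1}(v)=0$ and $\ex_{j+1}(v')=1$. This completes the induction. Finally, $e_\ell$ has to balance the block of the head of $e_{\ell-1}$. So it leaves this vertex, and hence it is the final edge.

If $e_1$ is the final edge, we apply the same argument with all edge directions reversed. It shows that $e_\ell$ is the start edge. Then we turn the schedule upside down and are in the first case.
\end{proof}

The walk describes a sequence of $T$ instructions leading from $q_0$ to $q_f$. If this sequence ends at cell $p$, the total displacement is $-1+p\Delta+1$. Hence $p=0$. It remains to check the pebbles.

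\begin{lma}\label{lma:legal}
This sequence of instructions never makes the number of pebbles on a site negative.
\end{lma}

\begin{proof}
Consider an instruction with label $\sigma$ that is executed at cell $p$. Its load change takes place at a height congruent to $p\Delta+\sigma-1$ modulo $P$. This number determines the site $(p,\sigma)$, and by Lemma~\ref{lma:decode}(b) its absolute value is at most $P/4$. So different sites used by the sequence have different residues modulo $P$.

For a residue $\rho$ and an integer height $y$, let $g_\rho(y)$ be the number of pebble bricks that are present at $y$ and start at a height congruent to $\rho$. The sum $\sum_\rho g_\rho(y)$ equals $k$ minus the load of the edge present at $y$. In particular, $g_\rho(0)=0$ for all $\rho$.

A pebble brick has height $P$, so it starts and ends at the same residue. From $y-1$ to $y$, therefore, only the value $g_\rho$ with $\rho\equiv y$ can change, and its increase equals the decrease of the load. It follows that the number of pebbles on a site always equals $g_\rho$ for the residue $\rho$ of this site. This value is non-negative.
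\end{proof}

This proves part (ii) of Lemma~\ref{lma:walker}. The next lemma is part (i); see Figure~\ref{fig:chain}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[font=\small]
\foreach \xa/\ya/\xb/\yb in {0/0/0.6/3.6, 0.6/2.4/1.2/3.6, 6.4/0/7/3.6, 5.8/0/6.4/1.8}
  \draw[fill=black!35] (\xa,\ya) rectangle (\xb,\yb);
\foreach \xa/\ya/\xb/\yb in {0.6/0/1.3/1.2, 0.6/1.2/1.5/2.4, 1.2/2.4/1.9/3.6,
  5.0/0/5.8/0.6, 5.1/0.6/5.8/1.8, 5.6/1.8/6.4/3.0, 5.7/3.0/6.4/3.6}
  \draw[fill=black!10] (\xa,\ya) rectangle (\xb,\yb) node[midway]{link};
\foreach \xa/\ya/\xb/\yb in {1.3/0/5.0/0.6, 1.3/0.6/5.1/1.2, 1.5/1.2/5.1/1.8,
  1.5/1.8/5.6/2.4, 1.9/2.4/5.6/3.0, 1.9/3.0/5.7/3.6}
  \draw (\xa,\ya) rectangle (\xb,\yb) node[midway]{edge brick};
\end{tikzpicture}
\caption{A schematic section of the tiling. The dark columns consist of pebble bricks. One pebble is picked up on the right and later dropped on the left.}
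\label{fig:chain}
\end{figure}

\begin{lma}\label{lma:draw}
An orderly accepting run of $T$ instructions yields a tiling of $W\times H$.
\end{lma}

\begin{proof}
Let $e_1,\dots,e_\ell$ be the walk from $s$ to $t$ that belongs to the run. Let $v_j$ be the head of $e_j$, and let $y_j$ be the total height of the edge bricks of $e_1,\dots,e_j$. We have $y_0=0$ and $y_\ell=H$. The states occur at the indices $j\equiv1\pmod 6$. By the choice of the loads, the right stack changes only at heights $y_j$ with odd $j$, and the left stack only at heights $y_j$ with even $j$.

We draw each pebble of the left stack as a column that has the width of the pebble brick, with the bottom of the stack at the left wall. The right stack is drawn in the same way at the right wall. A pebble keeps its position in its stack until it is popped, and both stacks are empty at the end. As the run is orderly, each pebble is pushed and popped at the same site. So the height of its column is a multiple of $P$, and we fill the column with pebble bricks.

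For $1\le j<\ell$, the link of $v_j$ has height $y_{j+1}-y_{j-1}$. We place it between the heights $y_{j-1}$ and $y_{j+1}$. It touches the left stack if $j$ is odd and the right stack if $j$ is even. This stack does not change strictly between these two heights. Links on the same side do not share a height.

Between $y_{j-1}$ and $y_j$ we have now placed the links of the inner endpoints of $e_j$, and $k$ minus the load of $e_j$ pebble columns. The free space between them is a rectangle. Its width is the total width of the unused resource units, so it is exactly the edge brick of $e_j$.
\end{proof}

\section{Simulating a Turing machine}\label{sec:tm}

By padding, there is a $\NEXP$-complete language $L$ that is accepted in nondeterministic time $2^{|x|}$. For a binary word $x$, let $N$ be the number with binary representation $1x$. We fix a nondeterministic one-tape Turing machine $\mathcal M$ with the following behaviour. It starts at cell $0$ of the tape ${\vdash}\,\square^N{\dashv}$, which occupies the cells $0,\dots,N+1$. It never leaves these cells, and it moves its head by one cell in each step. It can reach its accepting state if and only if $x\in L$, and in this case it can do so in $N^{\mathcal O(1)}$ steps. To obtain $\mathcal M$, count the blanks in binary to recover $x$, and then simulate the machine for $L$ on separate tracks of the tape.

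\begin{lma}\label{lma:tm}
From $x$ we can compute in polynomial time a walker and an integer $T=N^{\mathcal O(1)}$ with the following properties. The numbers of states, labels and instructions do not depend on $x$. We have $k=N+2$, and all moves have absolute value at most $N+1$. If $x\in L$, there is an orderly accepting run of $T$ instructions. If there is any accepting run, then $x\in L$.
\end{lma}

\begin{proof}
The labels are the tape symbols and one further label $*$. To \emph{pick} or \emph{drop} $\sigma$ means to pick up or drop one pebble at the site with label $\sigma$ in the current cell. To \emph{wander} means to make any number of moves from $\{-1,0,1\}$ without changing the load. We give the side in parentheses. The walker passes through the following stages. Apart from $q_0$ and $q_f$, its states have load $0$ or $1$.
\begin{enumerate}
\item Drop all $k$ pebbles on $(0,*)$ (right). Pick $*$ (right) and drop $\vdash$ (left).
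\item Repeat any number of times: pick $*$ (right), wander, drop $\square$ (left), wander.
\item Pick $*$ (right), move by $N+1$, and drop $\dashv$ (left).
\item Pick $\dashv$ (left), drop $\dashv$ (right), and move by $-1$. Then repeat any number of times: pick $\square$ (left), drop $\square$ (right), and move by $-1$. Finally pick $\vdash$ (left) and drop $\vdash$ (right).
\item Simulate $\mathcal M$, storing its state and the direction of its last move. For a transition that reads $\sigma$, writes $\sigma'$ and moves by $m$, pick $\sigma$, drop $\sigma'$ and move by $m$. The pick is on the left if the last move of $\mathcal M$ was $-1$. Otherwise, and in the first step, it is on the right. The drop is on the left if $m=1$, and on the right if $m=-1$.
\item Once $\mathcal M$ is in its accepting state, wander and pick and drop single pebbles freely, with any label and side. Finally, pick up $k$ pebbles with label $*$ (left) and enter $q_f$.
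\end{enumerate}

Consider an accepting run. Before stage 6, pebbles with label $*$ lie only in cell $0$. So after stage 3 there is exactly one pebble with label $\vdash$, which lies in cell $0$, and exactly one with label $\dashv$, which lies in cell $N+1$. Stage 4 therefore leads from cell $N+1$ to cell $0$, and it finds a pebble with label $\square$ in each of the cells $N,\dots,1$. This accounts for all $k=N+2$ pebbles. Hence at the start of stage 5 each of the cells $0,\dots,N+1$ holds exactly one pebble, and the labels spell the initial tape. Each simulated step preserves this correspondence between pebbles and tape. Since stage 6 is reached, $\mathcal M$ accepts, and $x\in L$.

Conversely, let $x\in L$. In stage 2 we drop the blanks in the cells $1,\dots,N$ in this order. After stage 3 the left stack holds the pebbles of the cells $0,\dots,N+1$ from bottom to top. Stage 4 moves them to the right stack, so that the pebble of cell $0$ is on top.

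In stage 5 we follow a shortest accepting computation. The left stack, read from bottom to top, followed by the right stack, read from top to bottom, always lists the cells in increasing order. The pebble of the current cell is on top of the stack from which the next pick is made.

In stage 6 we first move all pebbles of the left stack to the right stack. Then we carry them one by one from the top of the right stack to the site $(0,*)$ on the left, and pick them all up. This run is orderly and has $N^{\mathcal O(1)}$ instructions. We let $T$ be a polynomial in $N$ that bounds its length, and insert moves by $0$ in stage 6 to reach exactly $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nexp} and Corollary~\ref{cor:nexp}]
All three problems are in $\NEXP$, since we can guess and check the positions of exponentially many items.

For hardness we apply Lemmas~\ref{lma:tm}, \ref{lma:walker} and~\ref{lma:frame} in this order. The number of types is bounded by a constant, and all numbers are $N^{\mathcal O(1)}=2^{\mathcal O(|x|)}$. Each of the following statements implies the next, and the last implies the first:
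\begin{enumerate}
\item $x\in L$;
\item the walker has an orderly accepting run of $T$ instructions;
\item the bricks tile $W\times H$;
\item the items can be packed into $W'\times H'$;
\item the items have a schedule in $W'\times H'$;
\item some multiset of bricks has a perfect schedule in $W\times H$;
\item the walker has an accepting run.
\end{enumerate}
So they are all equivalent, and statements 3, 4 and 5 give the three reductions. If rotations are allowed, we multiply all heights, including that of the container, by the container width plus one. This does not change the answer, and no rotated item fits.

By the nondeterministic time hierarchy theorem \cite{SFM78} we have $\NP\ne\NEXP$, so no $\NEXP$-hard problem is in $\NP$. An algorithm that is polynomial in the numerical values would decide $L$ in time $2^{\mathcal O(|x|)}$, which implies $\EXP=\NEXP$.
\end{proof}

\section{Reducing the width to four}\label{sec:four}

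In a strip of width four there is no room for separate resources. Instead, we store the whole state of a computation in the digits of one offset. We reduce from the following problem.

\medskip\noindent
\Ord: We are given $z_0\in\mathbb Z_{\ge0}^r$ and $v_1,\dots,v_m\in\mathbb Z^r$ with positive multiplicities $\ell_1,\dots,\ell_m$, all in binary. Is there a sequence that contains each $v_j$ exactly $\ell_j$ times, such that $z_0$ plus the sum of any prefix is non-negative in every coordinate?

\begin{lma}\label{lma:ord}
There are constants $r$ and $m$ for which \Ord\ is $\PSPACE$-hard.
\end{lma}

\begin{proof}
We use the standard simulation of Turing machines by counter machines \cite{FMR68}. An instruction of a counter machine either increases a counter, or tests whether a counter is zero and decreases it if it is not. By padding, some $\PSPACE$-complete language $L$ is decided by a one-tape machine in linear space, and hence in time $2^{\mathcal O(|x|)}$. Store the two halves of the tape as integers in a fixed base. A step then takes a constant number of multiplications and divisions by this base.

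This gives a fixed deterministic counter machine that decides whether $x\in L$ when it is started with the number $1x$ in its first counter. Its running time and all counter values are at most some $Z=2^{\mathcal O(|x|)}$, which we can compute. We may assume that every instruction changes the state and that the accepting state has no instruction.

We use one coordinate for each state. It is $1$ for the current state and $0$ otherwise. A counter with value $g$ gets two coordinates, with values $g$ and $Z-g$. The vector $z_0$ describes the initial configuration. Each of the following vectors also moves the $1$ from the old state to the new state, so it can be applied only in the old state. An increase adds $(1,-1)$ to the two coordinates of the counter, and a decrease adds $(-1,1)$. The outcome ``zero'' of a test is simulated by two vectors with a new intermediate state. The first adds $(0,-Z)$ and the second adds $(0,Z)$.

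Let $m-1$ be the number of these vectors. Each of them gets multiplicity $Z$. We add a \emph{release vector} of multiplicity $1$. It has the entry $-1$ at the accepting state and $mZ^2$ in all other coordinates.

In a valid sequence, the vectors before the release vector describe a computation of the machine. The release vector can be applied only if this computation has reached the accepting state. Conversely, if the machine accepts, we follow its computation, apply the release vector, and append the unused vectors in any order. They do not decrease the coordinate of the accepting state, and they decrease each other coordinate by less than $mZ^2$ in total.
\end{proof}

\begin{lma}\label{lma:four}
From an instance of \Ord\ we can compute in polynomial time an equivalent instance of \Pack\ with $W=4$ and at most $m+r+11$ types.
\end{lma}

We define the items and pack them for a yes-instance. The converse is shown in three steps: we determine the columns of the items, then their vertical order, and finally we read off a valid sequence.

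We append a \emph{clock coordinate}, which is $0$ in $z_0$ and $1$ in every $v_j$. This does not change the answer. Let $\ell=\sum_j\ell_j$ and $z_\ell=z_0+\sum_j\ell_jv_j$. If $z_\ell$ has a negative entry, we output a fixed no-instance. Otherwise let $u=\|z_0\|_\infty+\ell\max_j\|v_j\|_\infty$, and let $U$ be the vector with all entries equal to $u$.

The heights are given as vectors of non-negative \emph{digits}. There are $r+1$ \emph{counter digits}, one for each coordinate of the instance. There are six further digits $A,B,c,\gamma,\delta,o$, with unit vectors $\e_A,\e_B,\e_c,\e_\gamma,\e_\delta,\e_o$. The items are as follows.

\begin{center}
\begin{tabular}{llll}
\toprule
type & width & height & multiplicity\\
\midrule
$A$ & 3 & $\e_A$ & $\ell+1$\\
$B$ & 3 & $\e_B$ & $\ell+1$\\
$a$ & 2 & $\e_\delta+\e_o$ & $\ell$\\
$b$ & 2 & $\e_o+\e_\gamma$ & $\ell$\\
$c$ & 2 & $\e_c$ & $\ell+1$\\
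$\alpha_j$ & 1 & $\e_\gamma+\e_B+\e_c+U+v_j$ & $\ell_j$\\
$\beta$ & 1 & $\e_c+\e_A+\e_\delta+U$ & $\ell$\\
$\gamma$ & 1 & $\e_\gamma$ & $\ell$\\
$\delta$ & 1 & $\e_\delta$ & $\ell$\\
$\lambda_1$ & 1 & $\e_B+\e_c+z_0$ & $1$\\
$\lambda_2$ & 1 & $\e_c+\e_A+z_\ell$ & $1$\\
filler $i$ & 1 & unit vector of counter digit $i$ & $2(\ell U+z_\ell)_i$\\
\bottomrule
\end{tabular}
\end{center}

We refer to the items of all types $\alpha_j$ as $\alpha$-items. The height bound is
\[
H=(\ell+1)(\e_A+\e_B+\e_c)+\ell(\e_\gamma+\e_\delta+\e_o)+\ell U+z_\ell .
\]
The height vectors of all items, weighted by their widths, sum to $4H$. We turn the vectors into integers by reading them in a base larger than every digit of $4H$. Then no carries occur when heights are added. So two sets of items have the same total height only if their vector sums agree.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[yscale=0.55,font=\small]
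\foreach \s in {0,5.4,10.8}{
\begin{scope}[xshift=\s cm]
\draw (0,1) rectangle (0.8,4) node[midway]{$B$};
\draw (0.8,1) rectangle (1.5,3) node[midway]{$c$};
\draw[fill=black!25] (1.5,1) rectangle (2,2);
\draw[fill=black!25] (1.5,2) rectangle (2,3);
\draw (2,0) rectangle (2.8,3) node[midway]{$A$};
\end{scope}}
\foreach \s in {0,5.4}{
\begin{scope}[xshift=\s cm]
\draw (2.8,0) rectangle (4.3,2) node[midway]{$a$};
\draw (4.3,1) rectangle (4.9,2) node[midway]{$\gamma$};
\draw[fill=black!25] (4.9,1) rectangle (5.4,2);
\draw (2.8,2) rectangle (3.4,3) node[midway]{$\delta$};
\draw[fill=black!25] (3.4,2) rectangle (3.9,3);
\draw (3.9,2) rectangle (5.4,4) node[midway]{$b$};
\draw (0.8,3) rectangle (3.9,4) node[midway]{$\beta$};
\draw (4.3,0) rectangle (7.4,1) node[midway]{$\alpha$};
\end{scope}}
\draw (0,0) rectangle (2,1) node[midway]{$\lambda_1$};
\draw (11.6,3) rectangle (13.6,4) node[midway]{$\lambda_2$};
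\foreach \i in {1,2,3,4} \node at (-0.35,\i-0.5) {$\i$};
\end{tikzpicture}
\caption{The packing for $\ell=2$, drawn with the height growing to the right. Fillers are gray. The fillers between $c$ and $A$ represent the current partial sum.}
\label{fig:four}
\end{figure}

Suppose that a valid sequence is given, and let $z_0,z_1,\dots,z_\ell$ be its partial sums, starting from $z_0$. They satisfy $0\le z_t\le U$. Write $[z]$ for a stack of fillers with total height $z$, and $\alpha^t$ for the $\alpha$-item of the $t$-th vector. We fill the four columns from bottom to top as follows, where the middle part is repeated for $t=1,\dots,\ell$:
\[
\begin{array}{llll}
\text{column 1:}& \lambda_1\,A & \big(a\;\alpha^t\,A\big) & \\[2pt]
\text{column 2:}& B\,c\,[z_0]\,A & \big(a\;\gamma\,[U-z_{t-1}]\,B\,c\,[z_t]\,A\big) & \\[2pt]
\text{column 3:}& B\,c\,[z_0]\,A & \big(\delta\,[U-z_{t-1}]\,b\,B\,c\,[z_t]\,A\big) & \\[2pt]
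\text{column 4:}& B & \big(\beta\;b\,B\big) & \lambda_2 .
\end{array}
\]
The counter part of $\alpha^t$ is $(U-z_{t-1})+z_t$, and that of $\beta$ is $z_{t-1}+(U-z_{t-1})$. Hence each item of width two or three starts at the same height in all of its columns; see Figure~\ref{fig:four}. Columns 2 and 3 each use fillers of total height $\ell U+z_\ell$. So all items are packed into $4\times H$.

From now on, consider any packing into $4\times H$. By the area count it has no empty space. So the height vectors of the items in each column sum to $H$.

\begin{lma}\label{lma:columns}
Possibly after mirroring the packing, all items other than the fillers occupy the same columns as in Figure~\ref{fig:four}, and the fillers lie in columns 2 and 3.
\end{lma}

\begin{proof}
Columns 2 and 3 both contain all items $A$ and $B$, which exhaust the digits $A$ and $B$ there. So the items $\alpha,\beta,\lambda_1,\lambda_2$ lie in the outer columns 1 and 4. They exhaust the digit $c$ and all counter digits of these two columns together. Hence the items $c$ and the fillers avoid the outer columns.

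The outer columns need $2\ell$ units of the digit $o$. Only the $2\ell$ items $a$ and $b$ have this digit, and none of them covers both outer columns. So each covers exactly one. Now the digits $\gamma$ and $\delta$ of the outer columns are exhausted as well, and the items $\gamma$ and $\delta$ avoid these columns.

In column 1, the digits $\gamma$ and $\delta$ minus the digit $o$ count the items $\alpha$ and $\beta$. So there are $\ell$ such items. By the digit $c$, column 1 contains exactly one of $\lambda_1$ and $\lambda_2$. After mirroring we may assume that it is $\lambda_1$. The clock digit of column 1 is then $\ell u$ plus the number of its $\alpha$-items, and it has to equal $\ell u+\ell$. So all $\alpha$-items lie in column 1, and the items $\beta$ and $\lambda_2$ lie in column 4.

The digits $A$ and $\delta$ of column 1 can now come only from the items $A$ and $a$, so all of these cover column 1. Likewise, by the digits $B$ and $\gamma$, all items $B$ and $b$ cover column 4. Finally, the items $a$ exhaust the digit $\delta$ in column 2, and the items $b$ exhaust the digit $\gamma$ in column 3. So the items $\delta$ lie in column 3 and the items $\gamma$ in column 2.
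\end{proof}

At a given height, let $\#X$ be the number of items of class $X$ that end at or below this height. At the bottom or top edge of an item, the items below that edge have the same vector sum in all columns of the item. Comparing digits gives the following identities.
\begin{align}
&\text{At edges of $A$, $a$ (columns 1, 2):} && \#c=\#B=\#\alpha+\#\lambda_1, && \#\gamma=\#\alpha. \label{eq:12}\\
&\text{At edges of $B$, $b$ (columns 3, 4):} && \#c=\#A=\#\beta+\#\lambda_2, && \#\delta=\#\beta. \label{eq:34}\\
&\text{At edges of $A$, $B$, $c$ (columns 2, 3):} && \#a=\#b=\#\gamma=\#\delta. && \label{eq:23}
\end{align}
In particular, at every edge of an item $A$ or $B$ we have
\begin{equation}\label{eq:level}
\#c-1\le\#a\le\#c .
\end{equation}
Let $A_t$ and $B_t$ be the $t$-th items $A$ and $B$ from the bottom.

\begin{lma}\label{lma:order}
Possibly after turning the packing upside down, the following holds for $t=1,\dots,\ell+1$. The item $B_t$ lies below $A_t$. Below $A_t$ there are $\lambda_1$ and exactly $t-1$ items $\alpha$. Below $B_t$ there are exactly $t-1$ items $\beta$, but not $\lambda_2$.
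\end{lma}

\begin{proof}
Consider an item $a$ and the maximal height interval around it that meets no item $A$, $B$ or $c$. At both ends of this interval we have $\#a=\#b$. This follows from \eqref{eq:23}, and it is trivial at the heights $0$ and $H$. So the interval also contains an item $b$. The numbers $\#A$, $\#B$ and $\#c$ are constant on the interval. By \eqref{eq:12} and \eqref{eq:34} they all have the same value, which we call the \emph{level} of the item $a$.

At the top edge of the higher of $A_t$ and $B_t$ we have $\#A=\#B=t$. Hence $\#c=t$, and $\#a\ge t-1$ by \eqref{eq:level}. At the bottom edge of the lower of $A_{t+1}$ and $B_{t+1}$ we get $\#c=t$ and $\#a\le t$ in the same way. The items $a$ of level $t$ lie between these two edges. So there is at most one for each $t\in\{1,\dots,\ell\}$. The second bound excludes level $0$, and the first excludes level $\ell+1$. As there are $\ell$ items $a$, each of the levels $1,\dots,\ell$ has exactly one.

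Therefore $\#a=t-1$ at the edges of $A_t$ and of $B_t$. By \eqref{eq:12}--\eqref{eq:23},
\begin{align*}
\#\alpha&=t-1\quad\text{and}\quad\#B=t-1+\#\lambda_1 &&\text{at }A_t,\\
\#\beta&=t-1\quad\text{and}\quad\#A=t-1+\#\lambda_2 &&\text{at }B_t.
\end{align*}
So $B_t$ is below $A_t$ if and only if $\lambda_1$ is below $A_t$. Likewise, $A_t$ is below $B_t$ if and only if $\lambda_2$ is below $B_t$.

If $B_1$ is below $A_1$, then $\lambda_1$ is below all items $A$. Hence $B_t$ is below $A_t$ for all $t$, and the lemma follows. Otherwise $\lambda_2$ is below all items $B$, and $A_t$ is below $B_t$ for all $t$. Turning the packing upside down then gives the first case.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:four}]
It remains to obtain a valid sequence from the packing. Let $v^1,\dots,v^\ell$ be the vectors of the $\alpha$-items from bottom to top, and let $0\le t\le\ell$. In column 1, the items below $A_{t+1}$ have the counter digits $z_0+tU+v^1+\dots+v^t$. In column 4, the items below $B_{t+1}$ have the counter digits $tU$. Both items also occupy column 2, where $B_{t+1}$ is the lower one. All digits of all items are non-negative, so $z_0+v^1+\dots+v^t\ge0$.
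\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pspace} and Corollary~\ref{cor:apx}]
Lemmas~\ref{lma:ord} and~\ref{lma:four} give the hardness for $W=4$. For a larger $W$ we add one item of size $(W-4)\times H$. It spans the full height, so in any packing it can be moved to the side.

For the upper bound, we guess the items and their positions in the order of their bottom edges. We store only the remaining multiplicities and, for each of the $W$ columns, the top edge of its highest item. If $W$ is polynomially bounded, this takes polynomial space, and nondeterministic polynomial space equals $\PSPACE$ \cite{Savitch70}.

For $W\le3$, we decide how many copies of each type start in each column, and require that the items in each column have total height at most $H$. This condition is clearly necessary. It is also sufficient. Put the items of full width at the bottom, followed by those covering columns 1 and 2. Put those covering columns 2 and 3 at the top, and fill in the items of width one. The condition is an integer program with at most $3d$ variables, which can be solved in polynomial time for fixed $d$ \cite{Lenstra83}.

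For the corollary, we exchange widths and heights in the instance of Lemma~\ref{lma:four}. The strip then has width $H$. We have $\OPT=4$ for a yes-instance and $\OPT\ge5$ otherwise. An approximation with a factor smaller than $5/4$ would separate these two cases.
\end{proof}

\section{Conclusion}

For every sufficiently large constant number of item types, deciding whether a given height suffices is polynomial up to width three, $\PSPACE$-complete from width four up to widths polynomial in the input length, and $\NEXP$-complete in general. Our constants are large, since they depend on the sizes of the simulated machines, and we have not tried to reduce them. In particular, the complexity of pallet loading, which has only two types, remains open. Our result shows that a polynomial algorithm for it cannot extend to every fixed number of types.

We expect that the structural result of \cite{JR19}, combined with integer programming in fixed dimension, gives a polynomial $(5/4+\eps)$-approximation for a fixed number of types with binary multiplicities. This would match Corollary~\ref{cor:apx}, but we have not proved it.

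\end{document}
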